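\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\M}{\mathfrak M}
\newcommand{\Sd}{{\mathbb S^d}}
\newcommand{\Ric}{\mathfrak R}
\newcommand{\PP}{\mathsf P}
\newcommand{\pp}{\mathsf p}
\newcommand{\rr}{\mathsf r}
\newcommand{\iM}[1]{\int_{\M}{#1}\,d\mu}
\newcommand{\iS}[1]{\int_{\Sd}{#1}\,d\sigma}

\title{Operators of critical order on compact manifolds:\\ rigidity, symmetrization, $Q$-curvature and spectral estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an optimal rigidity theorem for equations of any order in $[d,d+2)$ on compact $d$-dimensional manifolds whose Ricci curvature is at least that of the unit sphere. It extends Obata's theorem to Branson's $Q$-curvature in all even dimensions: on a compact Einstein manifold with positive scalar curvature, other than the round sphere, the only conformal metrics with constant $Q$-curvature are the constant multiples of the Einstein metric. In odd dimensions the same holds for the $Q$-curvature of order $d+1$. The method, based on symmetrization and on the Kazdan--Warner identity, also gives sharp inequalities and a ground state estimate.

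\medskip\noindent{\bf Op\'erateurs d'ordre critique sur les vari\'et\'es compactes : rigidit\'e, sym\'etrisation, $Q$-courbure et estimations spectrales.}

\smallskip\noindent{\bf R\'esum\'e.} Nous d\'emontrons un th\'eor\`eme de rigidit\'e optimal pour des \'equations d'ordre compris dans $[d,d+2)$, sous une minoration de la courbure de Ricci. Il \'etend le th\'eor\`eme d'Obata \`a la $Q$-courbure de Branson en toute dimension paire, et \`a la $Q$-courbure d'ordre $d+1$ en dimension impaire. La m\'ethode fournit aussi des in\'egalit\'es optimales et une estimation de l'\'etat fondamental.
\end{abstract}

\section{Conformally invariant operators on the sphere}\label{Sec:Sphere}

Let us first collect what is known in the model case. Throughout, $d\ge2$. We write $L_0=-\Delta_\Sd$ and denote by $d\sigma$ the uniform probability measure on $\Sd$. According to \cite{BVV}, which builds on \cite{GS,Obata}, the positive solutions of
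\[
L_0\,v+\tfrac\lambda{q-2}\,\big(v-v^{q-1}\big)=0
\]
are constant if $q>2$ is subcritical and $0<\lambda\le d$. This remains true on compact manifolds whose Ricci curvature is at least that of $\Sd$. The result was refined in \cite{DEL} by means of a nonlinear flow and was turned into optimal spectral estimates in \cite{DELL}; see \cite{Chakraborty,MWWZ} for recent variants. Our purpose is to obtain such a rigidity result for operators whose order is at least the dimension.

Fix $a\in[0,1)$ and define, for $z\ge0$,
\begin{equation}\label{Eq:p}
\pp(z):=\frac{\Gamma(B+\rho+a+1)}{\Gamma(B-\rho-a)}\,,\quad\mbox{where}\quad\rho:=\tfrac{d-1}2\,,\quad B:=\sqrt{z+\rho^2}\,,
\qquad\gamma:=\frac{\Gamma(d+a)}{\Gamma(1-a)}\,.
\end{equation}
Then $\PP_0:=\pp(L_0)$ is the conformally covariant operator of order $d+2\,a$ on $\Sd$: see \cite{Beckner,Branson}. On spherical harmonics of degree $k$, where $L_0$ acts as $z_k:=k\,(k+d-1)$, it acts as $\pp(z_k)=\Gamma(k+d+a)/\Gamma(k-a)$. Hence
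\begin{equation}\label{Eq:Recursion}
\pp(0)=-\,a\,\gamma\,,\quad\pp(z_1)=(d+a)\,\gamma\,,\quad\pp(z_{k+1})=\frac{k+d+a}{k-a}\,\pp(z_k)\quad\forall\,k\ge1\,.
\end{equation}
The conformally invariant equations are
\begin{equation}\label{Eq:Critical}
\PP_0\,w=\gamma\,\big(e^{d\,w}-1\big)\quad\mbox{if}\quad a=0\,,\qquad\PP_0\,u=-\,a\,\gamma\,u^{-1-d/a}\,,\quad u>0\,,\quad\mbox{if}\quad a>0\,.
\end{equation}
Let $\theta$ be the distance to a fixed pole, $\ell:=\cos\theta$ and $v_R:=\cosh R-\ell\,\sinh R$ with $R\ge0$. Up to rotations, the smooth solutions of \eqref{Eq:Critical} are $w=-\log v_R$ and $u=v_R^a$, that is, those produced by M\"obius transformations. See \cite{CY,WX} for $a=0$ and \cite{Li} for $a>0$. The proofs use moving planes or moving spheres, and so depend on the symmetries of $\Sd$.

Two sharp inequalities are attached to $\PP_0$. Denote by $\bar F$ the mean of $F$ and let
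\[
\mathcal E_0[F]:=\gamma\iS{(F-\bar F)\,\PP_0^{-1}(F-\bar F)}\,.
\]
By the Funk--Hecke formula, the logarithmic Hardy--Littlewood--Sobolev inequality of \cite{Beckner,CL} and the reversed Hardy--Littlewood--Sobolev inequality of \cite{DZ} read, for $F\ge0$,
\begin{align}
\tfrac d2\,\mathcal E_0[F]&\le\iS{F\,\log F}&&\mbox{if}\quad a=0\quad\mbox{and}\quad\bar F=1\,,\label{Eq:LogHLS}\\
a\,\mathcal E_0[F]&\le\bar F^2-\|F\|_{d/(d+a)}^2&&\mbox{if}\quad a>0\,.\label{Eq:RevHLS}
\end{align}
Here $\|F\|_p:=(\int|F|^p)^{1/p}$, also for $p<1$. These inequalities will be needed only in Section~\ref{Sec:Spectral}.

For rigidity we need conformal covariance only in its infinitesimal form, an identity of Kazdan--Warner type \cite{KW}. We include a proof.

\begin{lem}\label{Lem:KW}
If $F\in\mathrm L^2(\Sd)$ and $\PP_0\,W=\gamma\,(F-1)$, then
\begin{equation}\label{Eq:KW}
\iS{F\,\big(\nabla\ell\cdot\nabla W+a\,\ell\,W\big)}=\iS{\ell\,F}\,.
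\end{equation}
\end{lem}

\begin{proof}
We have $W\in\mathrm H^2(\Sd)$, so we may expand $F=\sum_kF_k$ and $W=\sum_kW_k$ in spherical harmonics. Testing $L_0(\ell\,W_k)=(d+z_k)\,\ell\,W_k-2\,\nabla\ell\cdot\nabla W_k$ with $F_j$ gives
\[
\iS{F_j\,\nabla\ell\cdot\nabla W_k}=\tfrac12\,(d+z_k-z_j)\iS{\ell\,F_j\,W_k}\,,
\]
and the last integral vanishes unless $|j-k|=1$. Since $z_{k+1}-z_k=2\,k+d$, the left-hand side of \eqref{Eq:KW} is
\[
\sum_{k\ge0}\left[(a-k)\iS{\ell\,F_{k+1}\,W_k}+(k+d+a)\iS{\ell\,F_k\,W_{k+1}}\right].
\]
For $k\ge1$ we have $W_k=\gamma\,F_k/\pp(z_k)$, and the bracket vanishes by \eqref{Eq:Recursion}. For $k=0$ we use $(d+a)\,W_1=F_1$ and $a\,W_0+F_0=1$, which is the mean of the equation. The bracket is then equal to $\iS{\ell\,F_1}=\iS{\ell\,F}$.
\end{proof}

\section{A rigidity result on compact manifolds and metrics of constant $Q$-curvature}\label{Sec:Rigidity}

In the rest of this note, $(\M,g)$ is a smooth, compact and connected Riemannian manifold of dimension $d\ge2$ with no boundary, whose Ricci tensor satisfies
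\[
\Ric\ge(d-1)\,g\,.
\]
We write $d\mu$ for the volume element divided by $\mathrm{vol}_g(\M)$, and we divide the area of hypersurfaces by the same number. Let $L:=-\Delta_g$ and $\PP:=\pp(L)$, with $\pp$ given by \eqref{Eq:p}. If $d+2\,a=2\,k$ is an even integer, then $\PP$ is the differential operator
\begin{equation}\label{Eq:Product}
\PP=\prod_{j=1}^k\Big(L+\big(\tfrac d2+j-1\big)\big(\tfrac d2-j\big)\Big)\,.
\end{equation}
The geometry will enter only through the number
\[
\eta:=\left(\frac{\int_0^{\pi/2}(\cos t)^{d-1}\,dt}{\int_0^{\mathrm{diam}(\M)/2}(\cos t)^{d-1}\,dt}\right)^{1/d}.
\]
By Myers' theorem $\eta\ge1$. By Cheng's maximal diameter theorem \cite{Cheng}, $\eta>1$ unless $(\M,g)$ is isometric to $\Sd$. Our first main result is the following.

\begin{thm}\label{Thm:Rigidity}
Let $a\in[0,1)$. Let $\Phi$ be a positive, nondecreasing $C^1$ function on an interval $J$ such that
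\begin{equation}\label{Eq:Subcritical}
(1-a\,t)\,\Phi'(t)<\big(a+d\,\eta^2\big)\,\Phi(t)\quad\forall\,t\in J\,.
\end{equation}
Then every smooth solution $w:\M\to J$ of
\begin{equation}\label{Eq:Main}
\PP\,w=\gamma\,\big(\Phi(w)-1\big)
\end{equation}
is constant. In particular:
\begin{enumerate}
\item[\rm(i)] if $a=0$ and $0<\lambda<d\,\eta^2$, the only smooth solution of $\PP\,w=(d-1)!\,\big(e^{\lambda\,w}-1\big)$ is $w=0$;
\item[\rm(ii)] if $a>0$ and $0<q<1+d\,\eta^2/a$, the only smooth positive solution of $\PP\,u=-\,a\,\gamma\,u^{-q}$ is $u=1$.
\end{enumerate}
\end{thm}

Statements (i) and (ii) correspond to $\Phi(t)=e^{\lambda\,t}$ and to $\Phi(t)=(1-a\,t)^{-q}$ with $u=1-a\,w$. On $\Sd$ both thresholds are optimal, because \eqref{Eq:Critical} has nonconstant solutions. On every other manifold, the critical values $\lambda=d$ and $q=1+d/a$ are covered by the theorem.

This has a geometric consequence. Let $k$ be the integer such that $2\,k\in\{d,d+1\}$. For an arbitrary metric $g$, let $P_g$ be the conformally covariant operator of order $2\,k$ constructed in \cite{GJMS}, and let $Q_g$ be the corresponding $Q$-curvature \cite{Branson}. They transform according to
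\begin{align}
P_g\,w+Q_g&=Q_{\hat g}\,e^{d\,w}&&\mbox{if $d$ is even and }\hat g=e^{2\,w}g\,,\label{Eq:Even}\\
P_g\,u&=-\,\tfrac12\,Q_{\hat g}\,u^{-2\,d-1}&&\mbox{if $d$ is odd and }\hat g=u^{-4}g\,.\label{Eq:Odd}
\end{align}
If $\Ric=(d-1)\,g$, then $P_g$ is given by \eqref{Eq:Product} and $Q_g=\gamma$, with $a=k-d/2$: see \cite{Gover}.

Obata \cite{Obata} proved that a metric of constant scalar curvature which is conformal to an Einstein metric on a compact manifold is itself Einstein. For the $Q$-curvature of order four and Einstein metrics of positive scalar curvature, the analogous statement is due to V\'etois \cite{Vetois}; see also \cite{Case}. These proofs rest on integral identities derived from the Bochner formula, and they give the cases $d=2$, $3$, $4$ of our second main result. To our knowledge, the cases $d\ge5$ are new.

\begin{thm}\label{Thm:Obata}
Let $(\M,g)$ be a compact connected Einstein manifold of dimension $d\ge2$ with positive scalar curvature. Let $\hat g$ be a metric conformal to $g$ whose $Q$-curvature of order $d$ (if $d$ is even) or $d+1$ (if $d$ is odd) is constant. Then $\hat g$ is Einstein. If $(\M,g)$ is not a round sphere, then $\hat g$ is a constant multiple of $g$.
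\end{thm}

\begin{proof}[Proof of Theorem~\ref{Thm:Obata} from Theorem~\ref{Thm:Rigidity}]
Scale $g$ so that $\Ric=(d-1)\,g$. Integrating \eqref{Eq:Even} or \eqref{Eq:Odd} shows that the constant $Q_{\hat g}$ is positive, and we scale $\hat g$ so that $Q_{\hat g}=\gamma$. We obtain the equation in (i) with $\lambda=d$, or the equation in (ii) with $a=1/2$ and $q=1+d/a$. If $\M$ is not the sphere, then $\eta>1$ and $\hat g=g$. On the sphere, the classification recalled in Section~\ref{Sec:Sphere} shows that $\hat g$ is the pull-back of $g$ by a M\"obius transformation.
\end{proof}

To prove Theorem~\ref{Thm:Rigidity}, we transfer the equation to $\Sd$ by symmetrization and then apply Lemma~\ref{Lem:KW}, although $\M$ itself need not have any conformal vector field. For second order equations in the plane, the idea of playing an isoperimetric inequality against a Pohozaev identity is due to Lions \cite{Lions} and was developed in \cite{CK}; see \cite{KP} for the $d$-Laplacian. Comparison of solutions by symmetrization goes back to Talenti \cite{Talenti} and Bandle \cite{Bandle}, and to B\'erard and Gallot \cite{BG} for the heat equation on manifolds. The point here is that $\PP$ splits into a factor whose inverse is an average of heat operators, and a second order factor which upgrades the comparison of integrals to a pointwise comparison of gradients.

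Let $C_m\subset\Sd$ be the cap of measure $m$ centered at the pole, and let $I(m)=dm/d\theta$ be the normalized area of its boundary. The L\'evy--Gromov inequality, in the form due to B\'erard, Besson and Gallot \cite{BBG}, states that every smooth open set $\Omega\subset\M$ satisfies
\begin{equation}\label{Eq:Iso}
\mathrm{area}(\partial\Omega)\ge\eta\,I\big(\mu(\Omega)\big)\,.
\end{equation}
A function on $\Sd$ which depends only on $\theta$ is called zonal. We regard it as a function of $m\in[0,1]$, and a prime denotes $d/dm$. If $H$ is zonal and $L_0H$ is bounded, then $H\in C^1(\Sd)$ and
\begin{equation}\label{Eq:Flux}
\int_{C_m}L_0H\,d\sigma=-\,I(m)^2\,H'(m)\,.
\end{equation}
For a function $h$ on $\M$, we denote by $h^*$ the zonal nonincreasing function with the same distribution. If $H$ is zonal, we write $h\prec H$ when $h$ and $H$ have the same mean and
\[
\int_Eh\,d\mu\le\int_{C_m}H\,d\sigma\quad\mbox{whenever}\quad\mu(E)=m\,.
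\]
For instance, $h\prec h^*$. The next lemma is Talenti's comparison, with a zeroth order term of either sign.

\begin{lem}\label{Lem:Talenti}
Let $c\in(-\infty,d)$ and $h\in C^\infty(\M)$. Let $H$ be a zonal function with the same mean as $h$, such that $L_0H$ is bounded and $(L-c)\,h\prec(L_0-c)\,H$. Then $h^*$ is Lipschitz on $\Sd$ and $h\prec H$. If moreover $c\ge0$, then $H-\eta^2\,h^*$ is nonincreasing.
\end{lem}

\begin{proof}
For $0<m_1<m_2<1$, apply the coarea formula and \eqref{Eq:Iso} on the set $\{h^*(m_2)<h<h^*(m_1)\}$, whose measure is at most $m_2-m_1$. This gives
\[
\big(h^*(m_1)-h^*(m_2)\big)\,\min_{[m_1,m_2]}I\le\|\nabla h\|_\infty\,(m_2-m_1)\,,
\]
so that $h^*$ is Lipschitz as a function of $\theta$.

Given $m\in(0,1)$, let $t:=h^*(m)$ and choose a set $E$ of measure $m$ with $\{h>t\}\subset E\subset\{h\ge t\}$. We claim that, for almost every $m$,
\begin{equation}\label{Eq:Level}
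-\,\eta^2\,I(m)^2\,(h^*)'(m)\le\int_EL\,h\,d\mu\,.
\end{equation}
If $t$ is a regular value of $h$, then
\[
\int_EL\,h\,d\mu=\int_{\{h=t\}}|\nabla h|\quad\mbox{and}\quad-\frac1{(h^*)'(m)}=\int_{\{h=t\}}\frac1{|\nabla h|}\,,
\]
and \eqref{Eq:Level} follows from the Cauchy--Schwarz inequality and \eqref{Eq:Iso}. By Sard's theorem and the absolute continuity of $h^*$, we have $(h^*)'(m)=0$ for almost every $m$ such that $t$ is a critical value. For such $m$ the right-hand side of \eqref{Eq:Level} is nonnegative: indeed $L\,h=0$ almost everywhere on $\{h=t\}$, and $\int_{\{h>t\}}L\,h\,d\mu\ge0$ by approximating $t$ from above by regular values. This proves the claim.

Let $y(m):=\int_0^m(H-h^*)$, so that $y(0)=y(1)=0$ and $y'$ is absolutely continuous on $[0,1]$. Since $\int_Eh\,d\mu=\int_0^mh^*$, our assumption together with \eqref{Eq:Flux} and \eqref{Eq:Level} yields
\begin{equation}\label{Eq:Comparison}
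-\,I^2\,\big(H-\eta^2\,h^*\big)'\ge c\,y\quad\mbox{a.e.}
\end{equation}
As $\eta\ge1$ and $(h^*)'\le0$, it follows that $-\,y''\ge c\,y/I^2$. Let $\zeta:=\max\{-y,0\}$. We have $\zeta\le C\,\min\{m,1-m\}$, so $\zeta/I$ is bounded. Multiplying the inequality by $\zeta$ and integrating gives
\[
\int_0^1|\zeta'|^2\,dm\le c\int_0^1\frac{\zeta^2}{I^2}\,dm\,.
\]
On the other hand, $y_1(m):=\int_0^m\ell$ is positive on $(0,1)$ and has simple zeros at both ends. By \eqref{Eq:Flux} it solves $-\,y_1''=d\,y_1/I^2$. Therefore
\[
\int_0^1\Big(|\zeta'|^2-d\,\frac{\zeta^2}{I^2}\Big)\,dm=\int_0^1\Big(\zeta'-\frac{y_1'}{y_1}\,\zeta\Big)^2\,dm\ge0\,.
\]
Since $c<d$, we conclude that $\zeta=0$. Thus $y\ge0$, which means that $h\prec H$. The last assertion now follows from \eqref{Eq:Comparison}.
\end{proof}

We can now compare solutions of equations of order $d+2\,a$.

\begin{prop}\label{Prop:Gradient}
Let $w$, $f\in C^\infty(\M)$ and $\kappa\in\mathbb R$ be such that $\PP\,w=\gamma\,(f-\kappa)$. Then there is a unique function $W$ on $\Sd$ with the same mean as $w$ such that $\PP_0\,W=\gamma\,(f^*-\kappa)$. It is zonal and of class $C^1$, and $W-\eta^2\,w^*$ is nonincreasing.
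\end{prop}

\begin{proof}
Integrating the equation on $\M$ gives $a\,\bar w+\bar f=\kappa$. This is also the relation required of the means on $\Sd$. Since $\pp(z_k)>0$ for $k\ge1$, the function $W$ exists, is unique and is zonal.

Let $b:=d-1+a$ and $c:=a\,b$, and notice that $0\le c<d$ because $0\le a<1$. With the notation of \eqref{Eq:p} we have $(B+\rho+a)\,(B-\rho-a)=z-c$, so that
\[
\rr(z)\,\pp(z)=\frac\gamma b\,(z-c)\,,\quad\mbox{where}\quad\rr(z):=\frac\gamma b\,\frac{\Gamma(B-\rho-a+1)}{\Gamma(B+\rho+a)}\quad\mbox{and}\quad\rr(0)=1\,.
\]
The two equations become
\begin{equation}\label{Eq:Split}
(L-c)\,w=b\,\big(\rr(L)\,f-\kappa\big)\,,\qquad(L_0-c)\,W=b\,\big(\rr(L_0)\,f^*-\kappa\big)\,.
\end{equation}

We claim that $\rr(z)=\int_{[0,\infty)}e^{-\,t\,z}\,d\nu(t)$ for a probability measure $\nu$ which depends only on $d$ and $a$. Let $\delta:=d-2+2\,a$. If $\delta=0$, then $\rr\equiv1$. If $\delta>0$, the claim follows from Euler's Beta integral and the subordination formula,
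\begin{align*}
\frac{\Gamma(B-\rho-a+1)}{\Gamma(B+\rho+a)}&=\frac1{\Gamma(\delta)}\int_0^\infty e^{-\,\tau\,(B-\rho-a+1)}\,\big(1-e^{-\tau}\big)^{\delta-1}\,d\tau\,,\\
e^{-\,\tau\,B}&=\int_0^\infty\frac\tau{\sqrt{4\,\pi\,t^3}}\;e^{-\,\tau^2/(4\,t)}\,e^{-\,t\,(z+\rho^2)}\,dt\,,
\end{align*}
because $B-\rho-a+1>0$ and $\rr(0)=1$.

Let $t>0$. Starting from $f\prec f^*$, we apply Lemma~\ref{Lem:Talenti} $n$ times with $-\,n/t$ in place of $c$. Resolvents preserve means, smoothness on $\M$ and boundedness on $\Sd$, so we get
\[
\big(1+\tfrac tn\,L\big)^{-n}f\prec\big(1+\tfrac tn\,L_0\big)^{-n}f^*\,.
\]
The relation $\prec$ is preserved by $\mathrm L^2$ limits and by averages. Letting $n\to\infty$ and then integrating with respect to $\nu$, we obtain $\rr(L)\,f\prec\rr(L_0)\,f^*$.

By \eqref{Eq:Split}, this means that $(L-c)\,w\prec(L_0-c)\,W$. Moreover $\rr(L_0)\,f^*$ is bounded, hence so are $W$ and $L_0W$ by elliptic regularity. A last application of Lemma~\ref{Lem:Talenti}, now with $c=a\,b\in[0,d)$, completes the proof.
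\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Rigidity}]
The function $f:=\Phi(w)$ is smooth by \eqref{Eq:Main}. Since $\Phi$ is nondecreasing, its rearrangement is $F:=f^*=\Phi(w^*)$. Let $W$ be given by Proposition~\ref{Prop:Gradient} with $\kappa=1$, and let $D:=W-w^*$. For a zonal function $H$ we have $\nabla\ell\cdot\nabla H=-\sin\theta\,\partial_\theta H$. Hence
\begin{equation}\label{Eq:Pointwise}
\nabla\ell\cdot\nabla D\ge(\eta^2-1)\,\nabla\ell\cdot\nabla w^*\quad\mbox{and}\quad\nabla\ell\cdot\nabla w^*\ge0\quad\mbox{a.e.}
\end{equation}
In particular, $D$ is nonincreasing. It also has mean zero.

Let us show that
\begin{equation}\label{Eq:Sign}
\iS{\ell\,F\,D}\ge0\,.
\end{equation}
We can write $D=\int_0^1(\mathbf 1_{C_m}-m)\,|D'(m)|\,dm$, so it is enough to check that
\[
\int_{C_m}\ell\,F\,d\sigma\ge m\,A\quad\forall\,m\in(0,1)\,,\quad\mbox{where}\quad A:=\iS{\ell\,F}\,.
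\]
Notice that $A\ge0$, since $F$ is nonincreasing. If $m\ge1/2$, then $\ell\,F\le0$ outside $C_m$, and so $\int_{C_m}\ell\,F\,d\sigma\ge A\ge m\,A$. On $C_{1/2}$ the function $\ell\,F$ is nonincreasing. Therefore, if $m<1/2$, then $\int_{C_m}\ell\,F\,d\sigma\ge2\,m\int_{C_{1/2}}\ell\,F\,d\sigma\ge m\,A$. This proves \eqref{Eq:Sign}.

We now insert $W=w^*+D$ in \eqref{Eq:KW} and find that
\[
\iS{F\,\big(\nabla\ell\cdot\nabla D+a\,\ell\,D\big)}=\iS{\ell\,(1-a\,w^*)\,\Phi(w^*)}-\iS{\Phi(w^*)\,\nabla\ell\cdot\nabla w^*}\,.
\]
By \eqref{Eq:Pointwise} and \eqref{Eq:Sign}, the left-hand side is at least $(\eta^2-1)\iS{\Phi(w^*)\,\nabla\ell\cdot\nabla w^*}$. In the first term on the right-hand side we use $\ell=L_0\,\ell/d$ and integrate by parts, which is legitimate because $w^*$ is Lipschitz. After multiplication by $d$, the result is
\[
\iS{\Big[(1-a\,w^*)\,\Phi'(w^*)-\big(a+d\,\eta^2\big)\,\Phi(w^*)\Big]\,\nabla\ell\cdot\nabla w^*}\ge0\,.
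\]
The bracket is negative by \eqref{Eq:Subcritical}, while $\nabla\ell\cdot\nabla w^*\ge0$. Hence $\partial_\theta w^*=0$ almost everywhere, and $w$ is constant.
\end{proof}

The condition $a\ge0$ is used twice: for the last assertion of Lemma~\ref{Lem:Talenti}, and for the sign of the term $a\iS{\ell\,F\,D}$. The argument does not apply to orders smaller than $d$, and we make no claim about the $Q$-curvatures of order strictly between $4$ and~$d$.

\section{Sharp inequalities and ground state estimates on Riemannian manifolds}\label{Sec:Spectral}

The assumptions on $\M$ are still those of Section~\ref{Sec:Rigidity}. By Lichnerowicz' theorem, the nonzero eigenvalues of $L$ are at least $d$, so $\PP$ is positive on functions with mean zero. As on the sphere, let
\[
\mathcal E[f]:=\gamma\iM{(f-\bar f)\,\PP^{-1}(f-\bar f)}\,.
\]

\begin{prop}\label{Prop:Inequalities}
For every $f\in C^\infty(\M)$ we have $\eta^2\,\mathcal E[f]\le\mathcal E_0[f^*]$. As a consequence:
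\begin{enumerate}
\item[\rm(i)] if $a=0$ and $0<\lambda\le d\,\eta^2$, then
\[
\log\iM{e^{\lambda\,(w-\bar w)}}\le\frac\lambda{2\,(d-1)!}\iM{w\,\PP\,w}\quad\forall\,w\in C^\infty(\M)\,;
\]
\item[\rm(ii)] if $a>0$, then $a\,\eta^2\,\mathcal E[f]\le\bar f^2-\|f\|_{d/(d+a)}^2$ for every smooth positive function $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w:=\gamma\,\PP^{-1}(f-\bar f)$, and let $W$ be given by Proposition~\ref{Prop:Gradient} with $\kappa=\bar f$. The function $W-\eta^2\,w^*$ is nonincreasing and has mean zero. The Hardy--Littlewood and Chebyshev inequalities give
\[
\eta^2\,\mathcal E[f]=\eta^2\iM{f\,w}\le\eta^2\iS{f^*\,w^*}\le\iS{f^*\,W}=\mathcal E_0[f^*]\,.
\]
Statement (ii) follows from \eqref{Eq:RevHLS}. For (i), let $w$ be any smooth function with mean zero and let $f:=e^{\lambda\,w}/\iM{e^{\lambda\,w}}$. By \eqref{Eq:LogHLS},
\[
\log\iM{e^{\lambda\,w}}=\lambda\iM{f\,w}-\iM{f\,\log f}\le\lambda\iM{(f-1)\,w}-\frac\lambda2\,\mathcal E[f]\,.
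\]
By the Cauchy--Schwarz inequality, the right-hand side is at most $\frac\lambda{2\,\gamma}\iM{w\,\PP\,w}$.
\end{proof}

On $\Sd$, (i) is the inequality of Beckner \cite{Beckner}. Theorem~\ref{Thm:Rigidity} says more than (i): for $\lambda<d\,\eta^2$, the constants are the only smooth critical points of the corresponding functional, and not merely its minimizers.

When $a>0$, the operator $\PP$ has exactly one negative eigenvalue, namely $-\,a\,\gamma$, whose eigenfunctions are the constants. We conclude with an estimate of the lowest eigenvalue $\lambda_1(\PP+V)$ for a positive potential $V$. It is a counterpart of the linear regime of the bounds obtained in \cite{DELL} for second order operators.

\begin{thm}\label{Thm:Spectral}
Let $a\in(0,1)$ and $p:=d/(d+2\,a)$. For any smooth positive potential $V$ such that $\|V\|_p\le a\,\gamma$, we have
\begin{equation}\label{Eq:Ground}
\lambda_1(\PP+V)\ge\|V\|_p-a\,\gamma\,.
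\end{equation}
If $\|V\|_p<a\,\gamma$, or if $\M$ is not the sphere, equality holds if and only if $V$ is constant.
\end{thm}

\begin{proof}
Let $f:=V^{(1+p)/2}$, so that $f^2/V=f^{d/(d+a)}=V^p$. By Proposition~\ref{Prop:Inequalities},
\begin{equation}\label{Eq:Negative}
N:=-\,a\,\gamma\iM{f\,\PP^{-1}f}=\bar f^2-a\,\mathcal E[f]\ge\|f\|_{d/(d+a)}^2+a\,(\eta^2-1)\,\mathcal E[f]>0\,.
\end{equation}
Thus the quadratic form of $\PP$ is negative at $\PP^{-1}f$. Since $\PP$ has only one negative eigenvalue, this form is nonnegative on the functions which are orthogonal to $f$. Write a smooth function $u$ as the sum of such a function and of a multiple of $\PP^{-1}f$. The cross term vanishes, and we get
\[
\iM{u\,\PP\,u}\ge-\,\frac{a\,\gamma}N\Big(\iM{u\,f}\Big)^2\ge-\,\frac{a\,\gamma}N\iM{V^p}\iM{V\,u^2}\ge-\,\frac{a\,\gamma}{\|V\|_p}\iM{V\,u^2}\,.
\]
With $t:=\|V\|_p/(a\,\gamma)\in(0,1]$, this means that $t\,\PP+V\ge0$. Hence
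\[
\PP+V\ge(1-t)\,\PP\ge-\,(1-t)\,a\,\gamma\,,
\]
which is \eqref{Eq:Ground}.

Constant potentials give equality. Conversely, assume that equality holds. If $t<1$, a ground state of $\PP+V$ must be a ground state of $\PP$. It is therefore constant, and the eigenvalue equation shows that $V$ is constant. If $t=1$, we must have $N=\|f\|_{d/(d+a)}^2$. When $\eta>1$, \eqref{Eq:Negative} then forces $\mathcal E[f]=0$, and again $V$ is constant.
\end{proof}

The range $\|V\|_p\le a\,\gamma$ cannot be enlarged on the sphere. Indeed, let $R>0$, $V:=a\,\gamma\,v_R^{-d-2\,a}$ and $u:=v_R^a$. Since $\iS{v_R^{-d}}=1$, we have $\|V\|_p=a\,\gamma$ and, by Jensen's inequality, $\iS{u^2}>1$. Moreover $(\PP_0+V)\,u=0$ by \eqref{Eq:Critical}. Using $u$ as a test function, we find that $\lambda_1(\PP_0+t\,V)<(t-1)\,a\,\gamma$ for every $t>1$.

\end{document}
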